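\documentclass{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\Fbar}{\overline{\mathbf F}_p}
\newcommand{\Mbar}{\overline M}
\newcommand{\En}{\mathcal E}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}

\numberwithin{equation}{section}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Complete curves in subvarieties of the moduli space of curves}
\author{Claude}
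\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over the algebraic closure of a finite field, we show that every closed subvariety of $M_g$ of dimension at least $2g$ contains a complete curve through any finite set of its points. The bound is sharp. It follows that the locus of curves of gonality exactly $d$ contains a complete curve if and only if $3\le d\le g/2+1$. In particular, there are non-isotrivial complete families of smooth trigonal curves of every genus $g\ge4$. We first bound the poles at infinity of sections of line bundles on such a subvariety, and then cut it down to a surface whose boundary can be contracted.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A family of curves over a complete base tends to acquire singular fibers. The problem of finding families that do not, that is, complete subvarieties of the moduli space $M_g$, goes back to Kodaira and Atiyah and to Oort \cite{Oort}. Such a subvariety has dimension at most $g-2$, by Diaz \cite{Diaz} in characteristic zero and Looijenga \cite{Looijenga} in general. There are two standard sources of examples (see \cite[Chapter~2]{HM}). Branched covers give complete families of special curves; in positive characteristic, Zaal \cite{Zaal} and Choi \cite{Choi} have sharpened this construction using the semi-ampleness theorem of Keel \cite{Keel}. The Satake compactification, whose boundary has codimension two for $g\ge3$, gives complete curves through any finite subset of $M_g$. Neither construction lets us prescribe the geometry of the fibers. In this paper, we construct complete curves inside a given subvariety of $M_g$.

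How large can a closed subvariety of $M_g$ be if it contains no complete curve? The hyperelliptic locus is an example of dimension $2g-1$. Over $\Fbar$, there is no larger one.

\begin{introtheorem}\label{intro:main}
Let $Z\subset M_g$ be a closed subvariety of dimension at least $2g$ over $\Fbar$, and let $W\subset Z$ be a closed subset of codimension at least two. Then every finite subset of $Z\setminus W$ lies on an irreducible complete curve contained in $Z\setminus W$.
\end{introtheorem}
\begin{proof}
This is Theorem~\ref{thm:main}.
\end{proof}

The theorem applies to every subvariety of codimension at most $g-3$, and hence to every divisor once $g\ge4$. There is no restriction on $p$.

What does it say about the classical loci? The stratification of $M_g$ by gonality begins with the hyperelliptic locus, and one may ask whether the later strata are also free of complete curves. The related question of affineness has been studied by Fontanari and Looijenga \cite{FL}, who stratify $M_g$ by affine varieties for $g\le5$ and ask about the trigonal locus in higher genus, and by Arbarello and Mondello \cite{AM} for the Weierstrass strata. The Satake argument already fails for the trigonal locus of genus $g\ge5$. Indeed, attaching an elliptic curve at a ramification point of a trigonal curve of genus $g-1$ gives a family of products of Jacobians of dimension $2g$, which is a divisor in the closure of this locus. We are not aware of an earlier construction, in any characteristic, of complete families of non-hyperelliptic trigonal curves of arbitrary genus.

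\begin{introtheorem}\label{intro:gonality}
Let $g\ge2$. Over $\Fbar$, the locus in $M_g$ of curves of gonality exactly $d$ contains a complete curve if and only if $3\le d\le g/2+1$. In this range, the locus has dimension $2g+2d-5$, and any finitely many points of a component of this dimension lie on an irreducible complete curve in that component.
\end{introtheorem}
\begin{proof}
This is Theorem~\ref{thm:gonality}.
\end{proof}

What takes the place of a boundary of codimension two? We keep only one of its consequences, a weak form of the Hartogs extension property.

\begin{definition}\label{def:concave}
Let $X$ be a normal projective variety of positive dimension and $U\subset X$ a dense open subset. A \emph{boundary divisor} is a prime divisor contained in $X\setminus U$. The pair $(X,U)$ is \emph{concave} if for every Cartier divisor $A$ on $X$ there is a number $t$ with the following property: for all $m\ge1$, every nonzero section of $O_X(mA)$ over $U$ has a pole of order at most $tm$ along every boundary divisor.
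\end{definition}

\begin{introtheorem}\label{intro:concave}\mbox{}
\begin{enumerate}
\item Let $Z\subset M_g$ be a closed subvariety of dimension at least $2g$ over any algebraically closed field. Let $X$ be the normalization of its closure in $\Mbar_g$, and $U\subset X$ the preimage of $Z$. Then $(X,U)$ is concave.
\item Let $(X,U)$ be a concave pair over $\Fbar$. Then every finite subset of $U$ lies on an irreducible complete curve contained in $U$.
\end{enumerate}
\end{introtheorem}
\begin{proof}
The two parts are Theorem~\ref{thm:concave} and Theorem~\ref{thm:criterion}.
\end{proof}

For surfaces, part (2) amounts to the contraction theorem of Artin \cite{Artin}. In general, it is a geometric relative of the Fekete--Szeg\H o theorem, in the form developed for curves by Rumely \cite{Rumely}. Versions of that theorem in higher dimension are studied by Chinburg, Moret-Bailly, Pappas and Taylor \cite{CMPT}. Ben Yaacov and Hrushovski \cite{BYH} prove an $L^1$ analogue over function fields, in which the conditions are met up to a small error. We need curves that miss the boundary exactly. We get them by showing that a concave variety of dimension at least three contains a concave hypersurface. A general ample hypersurface will not do, since its boundary may well be ample. We must use a linear system with base points at infinity, and the main work is to control the boundary divisors that these base points create.

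Two limitations should be stated. We construct curves only, so the results do not bear on the sharpness of the bound $g-2$. Also, Theorem~\ref{intro:concave}(2) is false over $\C$ (Remark~\ref{rem:complex}), and we do not know whether Theorem~\ref{intro:main} and Theorem~\ref{intro:gonality} hold there. The complete families in Theorem~\ref{intro:gonality} do exist over every algebraically closed field of positive characteristic, by base change.

\subsubsection*{Organization}
Section~\ref{sec:concave} contains the formal properties of concave pairs and the case of surfaces. Section~\ref{sec:moduli} proves that large subvarieties of $M_g$ are concave. The next two sections are independent of moduli: Section~\ref{sec:moving} estimates the moving parts of linear systems on a concave variety, and Section~\ref{sec:hypersurface} uses them to find the concave hypersurface. The complete curves are constructed in Section~\ref{sec:curves}, and the gonality strata are treated in Section~\ref{sec:gonality}.

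\subsubsection*{Conventions}
The ground field $k$ is algebraically closed. Varieties are reduced and irreducible. Moduli spaces are coarse, and the classes $\lambda$, $\psi_i$, $\delta$ on the moduli stacks are viewed as $\Q$-Cartier classes on them. A $\Q$-Cartier divisor and its pullbacks are denoted by the same letter. An inequality between divisors is an inequality between their coefficients.

On a projective variety, a $\Q$-Cartier class is big if and only if it is the sum of an ample class and an effective one, and it is pseudoeffective if it is a numerical limit of big classes. Both properties can be tested after pullback along a finite surjective morphism.

\section{Concave varieties}\label{sec:concave}

In this section, we record how concavity behaves under alterations, and we treat concave surfaces.

\subsection{Pole orders}
Let $X$ be a normal projective variety, $A$ a Cartier divisor, and $s$ a nonzero rational section of $O_X(A)$. If $E$ is a prime divisor on a normal birational model of $X$, we compute $\ord_E(s)$ using a generator of $O_X(A)$ at the center of $E$. The \emph{pole order} of $s$ along $E$ is $-\ord_E(s)$.

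Suppose that $X\setminus U$ is the support of an effective $\Q$-Cartier divisor $D$. For a nonzero $s\in H^0(U,O_X(A))$, set
\[
r(s)=\min\{r\ge0 \mid \dv(s)+rD\ge0\}.
\]

\begin{lemma}\label{lem:max}
The number $r(s)$ is unchanged by pullback along a birational morphism of normal projective varieties. If $r(s)>0$, then some boundary divisor $\Theta$ has coefficient zero in $\dv(s)+r(s)D$. For such a $\Theta$, the class $(A+r(s)D)|_\Theta$ is $\Q$-linearly equivalent to an effective divisor.
\end{lemma}
\begin{proof}
A $\Q$-Cartier divisor is effective if and only if its pullback is. The second assertion is the minimality of $r(s)$. For the third, restrict $\dv(s)+r(s)D$ to $\Theta$, which is not contained in its support.
\end{proof}

\subsection{Alterations}
\begin{lemma}\label{lem:formal}
Let $X$ be a normal projective variety of positive dimension and $U\subset X$ a dense open subset.
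\begin{enumerate}
\item If the condition of Definition~\ref{def:concave} holds for one big Cartier divisor $A$, then $(X,U)$ is concave.
\item Let $\pi\colon X'\to X$ be a surjective, generically finite morphism from a normal projective variety, and $W\subset X$ a closed subset of codimension at least two. If $(X,U)$ is concave, then so is $(X',\pi^{-1}(U\setminus W))$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Given a Cartier divisor $B$, choose $a\ge1$ and a nonzero global section $\sigma$ of $O_X(aA-B)$. If $s$ is a section of $O_X(mB)$ over $U$, then $s\sigma^m$ is a section of $O_X(maA)$ over $U$. Hence the pole order of $s$ along a boundary divisor $E$ is at most $m(at+\ord_E\sigma)$.

(2) Let $A$ be ample on $X$, with an integer $t\ge0$ as in Definition~\ref{def:concave}. Let $D$ be an effective Cartier divisor containing all the boundary divisors of $X$. View a section of $O_{X'}(mA)$ over $\pi^{-1}(U\setminus W)$ as a rational function $\phi$, and let $x^e+a_1x^{e-1}+\dots+a_e$ be its minimal polynomial over $k(X)$.

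Let $P\subset X$ be a prime divisor meeting $U$, and $\alpha$ a local equation of $A$ at its generic point. This point lies in $U\setminus W$. Since $\pi$ is proper, $\alpha^m\phi$ is integral over $O_{X,P}$, and so $\alpha^{im}a_i\in O_{X,P}$. Thus $a_i$ is a section of $O_X(imA)$ over $U$. By concavity, it is a global section of $O_X(im(A+tD))$. Since $X'$ is normal, the equation of $\phi$ now shows that $\phi$ is a global section of $O_{X'}(m(A+tD))$. As $A$ is big on $X'$, we conclude by (1).
\end{proof}

In place of resolution of singularities, we use the following well-known consequence of the work of de Jong.

\begin{lemma}\label{lem:factorial}
Let $X$ be a projective variety in characteristic $p>0$. There is a birational morphism $X'\to X$ with $X'$ normal, projective and $\Q$-factorial.
\end{lemma}
\begin{proof}
By \cite[Theorem~7.3]{deJong}, there is an alteration $X_1\to X$ with $X_1$ smooth and projective, and a finite group $\Gamma$ acting on $X_1$ over $X$, such that $k(X_1)^\Gamma$ is purely inseparable over $k(X)$. Set $V=X_1/\Gamma$, and choose a power $q$ of $p$ with $k(V)^q\subset k(X)$. Let $X'$ be the normalization of the projective variety $(V,O_V^q)$ in $k(X)$. It has the same underlying space as $V$, and its structure sheaf is $O_V\cap k(X)$. Hence $V\to X$ factors through a birational morphism $X'\to X$. The map $X_1\to X'$ is finite and surjective, so taking norms shows that $X'$ is $\Q$-factorial.
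\end{proof}

\subsection{The case of surfaces}
The next statement is the only place where we need the ground field to be $\Fbar$. It is essentially due to Artin \cite{Artin}.

\begin{proposition}\label{prop:surface}
Let $X$ be a smooth projective surface over $\Fbar$ and $D\subset X$ a nonzero reduced divisor. Suppose that $(X,U)$ is concave, where $U=X\setminus D$. Then every finite set $S\subset U$ lies on an irreducible complete curve in $U$.
\end{proposition}
\begin{proof}
Let $A$ be ample, with $t$ as in Definition~\ref{def:concave}. The intersection matrix of the components of $D$ has non-negative entries off the diagonal. Its largest eigenvalue therefore has an eigenvector $N$ with non-negative coefficients. Suppose that this eigenvalue is non-negative. Then $N$ is nef, and $A+xN$ is ample for all $x\ge0$. By approximation, $A+N'$ is ample for some effective $\Q$-divisor $N'$ supported on $D$ with a coefficient greater than $t$. For sufficiently divisible $m$, a general section of $O_X(m(A+N'))$ contradicts the choice of $t$. Hence the matrix is negative definite.

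It follows that there is an effective $\Q$-divisor $G$ supported on $D$ such that $A+G$ has degree zero on every component of $D$. The class $A+G$ is big, and has positive degree on all other curves. A nef and big class on a projective surface over $\Fbar$ is semi-ample \cite[Corollary~0.3]{Keel}. So $A+G$ defines a birational morphism to a normal projective surface, which identifies $U$ with the complement of a finite set. A general hypersurface section of large degree through $S$ is irreducible and misses this finite set.
\end{proof}

\begin{remark}\label{rem:complex}
Over $\C$, the proposition fails by a classical example. Take ten points on a smooth plane cubic whose classes, together with the class of a line, are linearly independent in the Picard group of the cubic. Let $X$ be the blowup of $\PP^2$ at these points and $D$ the strict transform of the cubic. Since $D^2=-1$, Lemma~\ref{lem:max} shows that $(X,X\setminus D)$ is concave. But $\Pic X\to\Pic D$ is injective, so every curve on $X$ meets $D$.
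\end{remark}

\section{The concavity of subvarieties of $M_g$}\label{sec:moduli}

In this section, the characteristic is arbitrary. Our goal is the following.

\begin{theorem}\label{thm:concave}
Let $g\ge2$, and let $Z\subset M_g$ be a closed subvariety of dimension at least $2g$. Let $X$ be the normalization of its closure in $\Mbar_g$, and $U\subset X$ the preimage of $Z$. Then $(X,U)$ is concave.
\end{theorem}

The proof is an induction through the boundary strata, so we must allow products. Write $\Mbar_1=\Mbar_{1,1}$. For a possibly empty tuple $\mathbf g=(g_1,\dots,g_r)$ of positive integers, set
\[
\Mbar_{\mathbf g}=\prod_i\Mbar_{g_i},\qquad M_{\mathbf g}=\prod_iM_{g_i},\qquad w(\mathbf g)=\sum_i(2g_i-1).
\]
Let $\delta_{\mathbf g}$ be the sum of the total boundary classes $\delta$ of the factors. It is represented by an effective $\Q$-Cartier divisor with support $\Mbar_{\mathbf g}\setminus M_{\mathbf g}$.

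We recall three facts. The first two are standard (see \cite[Chapter~XVII]{ACG}); they come from the local deformation theory of a node and hold in all characteristics. For the gluing map $\xi\colon\prod_v\Mbar_{h_v,n_v}\to\Mbar_g$ of a stable graph, we have
\begin{equation}\label{eq:gluing}
\xi^*\delta=\sum_v\Bigl(\delta-\sum_{i=1}^{n_v}\psi_i\Bigr)_v,
\end{equation}
where the subscript indicates the factor. For the map $\pi\colon\Mbar_{h,n}\to\Mbar_{h,n-1}$ that forgets the last point, we have
\begin{equation}\label{eq:forget}
\delta-\sum_{i\le n}\psi_i=\pi^*\Bigl(\delta-\sum_{i<n}\psi_i\Bigr)-\psi_n.
\end{equation}
The third fact is \cite[Theorem~0.4]{Keel}: the class $\psi_n$ is nef on $\Mbar_{h,n}$, and it is big on every closed subvariety that meets $M_{h,n}$. Keel's statement concerns the universal curve over $\Mbar_{h,n-1}$. The two remaining cases are clear, since $\Mbar_{0,3}$ is a point and $\psi_1$ is ample on $\Mbar_{1,1}$. On a point, we regard every class as ample.

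\begin{lemma}\label{lem:restriction}
Let $\Theta\subset\Mbar_{\mathbf g}$ be a closed subvariety disjoint from $M_{\mathbf g}$. There exist a tuple $\mathbf h$ with $w(\mathbf h)<w(\mathbf g)$, a finite surjective morphism of varieties $\Theta'\to\Theta$, and a morphism $\phi\colon\Theta'\to\Mbar_{\mathbf h}$ whose image meets $M_{\mathbf h}$, such that
\[
R=\phi^*\delta_{\mathbf h}-\delta_{\mathbf g}|_{\Theta'}
\]
is nef. If $\mathbf g$ consists of a single integer $g\ge2$, then $R$ is also big.
\end{lemma}
\begin{proof}
We modify the factors of $\Mbar_{\mathbf g}$ one at a time. If the image of $\Theta$ in $\Mbar_{g_i}$ meets $M_{g_i}$, we keep the factor and put $g_i$ in $\mathbf h$. If $g_i=1$ and the image is the boundary point, we replace the factor by that point and omit $g_i$.

In the remaining case, $g_i\ge2$ and the general point of the image is a singular stable curve. We replace the factor by the source $\prod_v\Mbar_{h_v,n_v}$ of the gluing map of its dual graph, and put the nonzero $h_v$ in $\mathbf h$. Every $n_v$ is positive, and
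\[
\sum_{h_v>0}(2h_v-1)\le 2g_i-2.
\]
Indeed, this is clear unless some $h_v$ equals $g_i$. In that event, the graph would be a tree with at least one edge whose other vertices have genus zero, and one of its leaves would be unstable. Since at least one factor is modified, we have $w(\mathbf h)<w(\mathbf g)$.

The modified product is finite over $\Mbar_{\mathbf g}$, and a general point of $\Theta$ is the image of a point in its interior. Let $\Theta'$ be a component of the preimage of $\Theta$ that meets the interior and dominates $\Theta$. Define $\phi$ by discarding the factors of genus zero, keeping only the first marked point in genus one, and forgetting all the marked points in higher genus.

By \eqref{eq:gluing} and repeated use of \eqref{eq:forget}, the class $R$ is a sum of pullbacks of $\psi$ classes. Hence it is nef. For every factor $\Mbar_{h_v,n_v}$ of positive dimension, one of the summands is the class $\psi_{n_v}$ of that factor. This class is big on the image $\Theta_v$ of $\Theta'$ in $\Mbar_{h_v,n_v}$, so it is the sum of an ample class and an effective class on $\Theta_v$. If $\mathbf g=(g)$ with $g\ge2$, then $\Theta'\subset\prod_v\Theta_v$. The ample classes add up to an ample class on $\Theta'$. The effective ones remain effective, since $\Theta'\to\Theta_v$ is surjective. Hence $R$ is big.
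\end{proof}

\begin{lemma}\label{lem:big}
Let $V$ be a projective variety and $\phi\colon V\to\Mbar_{\mathbf g}$ a morphism whose image meets $M_{\mathbf g}$. If $\phi^*\delta_{\mathbf g}$ is big, then $\dim V\le w(\mathbf g)$.
\end{lemma}
\begin{proof}
We use induction on $w(\mathbf g)$. The hypothesis implies that $\phi$ is generically finite onto its image, and that $\delta_{\mathbf g}$ is big on the image. So we may assume that $V$ is the normalization of the image. The statement is clear if $\dim V\le1$, and in particular if $\mathbf g$ is empty. Let $\dim V\ge2$.

Let $A$ be ample on $V$. Since $\delta_{\mathbf g}$ is big, $O_V(-A)$ has a nonzero section $s$ over the preimage of $M_{\mathbf g}$. It has no nonzero global section, so $r(s)>0$ with respect to $D=\delta_{\mathbf g}$. By Lemma~\ref{lem:max}, the class $r(s)\delta_{\mathbf g}-A$ is effective on some boundary divisor $\Theta$ of $V$. Thus $\delta_{\mathbf g}$ is big on $\Theta$, and on its image in $\Mbar_{\mathbf g}$. Apply Lemma~\ref{lem:restriction} to this image. The pullback of $\delta_{\mathbf h}$ to $\Theta'$ is the sum of a big class and a nef class, and hence is big. By induction,
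\[
\dim V-1=\dim\Theta'\le w(\mathbf h)\le w(\mathbf g)-1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:concave}]
Let $A$ be ample on $X$, and take $D=\delta$. Suppose that $(X,U)$ is not concave. By Lemma~\ref{lem:formal}(1), there are nonzero sections $s_i$ of $O_X(m_iA)$ over $U$ with $r(s_i)/m_i\to\infty$. After passing to a subsequence, Lemma~\ref{lem:max} gives a single boundary divisor $\Theta$ on which all the classes $\delta+(m_i/r(s_i))A$ are effective. Hence $\delta|_\Theta$ is pseudoeffective.

Apply Lemma~\ref{lem:restriction} to the image of $\Theta$ in $\Mbar_g$. This time $R$ is big, so $\phi^*\delta_{\mathbf h}=\delta+R$ is big on $\Theta'$. Lemma~\ref{lem:big} gives $\dim\Theta\le w(\mathbf h)\le2g-2$. This contradicts $\dim\Theta=\dim Z-1\ge2g-1$.
\end{proof}

\section{The moving parts}\label{sec:moving}

In this section and the next, $k$ has characteristic $p>0$. We fix a smooth projective variety $X$ of dimension $n\ge3$ and a nonzero reduced divisor $D\subset X$ such that $(X,U)$ is concave, where $U=X\setminus D$. We also fix a very ample divisor $A$, an integer $t\ge1$ as in Definition~\ref{def:concave}, and a positive integer $c$ such that $cA+D$ and $cA-D$ are ample and $(c-n-1)A-K_X$ is globally generated. Thus
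\[
H^0(U,O_X(mA))=H^0(X,O_X(m(A+tD)))\quad\text{for all }m\ge1.
\]
The letters $C$, $C_1$, $C_2$ denote positive constants that depend only on these data. The value of $C$ may change from line to line.

A \emph{model} is a normal projective variety with a birational morphism to $X$. For a prime divisor $E$ on a model, set $d_E=\ord_E(D)$. The boundary divisors of the model are those with $d_E>0$. Let $P_m(E)$ be the largest pole order along $E$ of a nonzero section of $O_X(mA)$ over $U$. Then $0\le P_m(E)\le tm\,d_E$, and $P_m(E)$ is superadditive in $m$. Hence
\[
\gamma(E):=\sup_m\frac{P_m(E)}m=\lim_{m\to\infty}\frac{P_m(E)}m\le t\,d_E.
\]

We say that a model \emph{resolves $m$} if the base ideal of $|m(A+tD)|$ becomes invertible on it. On such a model, set
\[
G_m=\sum_E\frac{P_m(E)}m\,E,\qquad L_m=A+G_m.
\]
Then $mL_m$ is the moving part of $|m(A+tD)|$. In particular, it is Cartier and globally generated, and its formation commutes with pullback to higher models. Whenever several of the $L_m$ occur together, we work on a model that resolves all the indices.

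\begin{proposition}\label{prop:moving}
For $m'\ge m\ge2c$, we have
\begin{enumerate}
\item $-\dfrac{ct}mD\le G_{m'}-G_m\le\dfrac{ct}mD$;
\item $D\cdot L_m^{n-1}\le C/m$.
\end{enumerate}
\end{proposition}

The first assertion comes from the following lemma. Its proof is the argument for the uniform global generation of test ideals in \cite{Mustata}, written in terms of the Frobenius roots of \cite{BMS}.

\begin{lemma}\label{lem:uniform}
For every prime divisor $E$ on a model and every $m\ge1$, we have $P_{m+c}(E)\ge m\gamma(E)$.
\end{lemma}
\begin{proof}
Let $q$ be a large power of $p$ and $F\colon X\to X$ the $q$th power Frobenius. For $1\le i\le n$, Serre vanishing gives
\[
H^i\bigl(X,F_*\omega_X\otimes O_X((n+1-i)A)\bigr)=H^i\bigl(X,\omega_X(q(n+1-i)A)\bigr)=0.
\]
By Castelnuovo--Mumford regularity, $F_*\omega_X\otimes O_X((n+1)A)$ is globally generated. The sheaf $F_*O_X$ is locally free, and duality identifies its dual with $F_*\omega_X\otimes\omega_X^{-1}$. By the choice of $c$, the bundle $(F_*O_X)^\vee\otimes O_X(cA)$ is globally generated.

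Set $H=A+tD$. Choose a global section $s$ of $O_X(qmH)$ that vanishes along $E$ to the least possible order, namely $qmt\,d_E-P_{qm}(E)$. Since $F_*O_X(qmH)=F_*O_X\otimes O_X(mH)$, it defines a map
\[
(F_*O_X)^\vee\to O_X(mH).
\]
Near the generic point of the center of $E$, trivialize $O_X(mH)$ and choose a basis $e_i$ of $F_*O_X$. If $s=\sum a_i^qe_i$, then the image of this map is generated by the $a_i$, and $q\min_i\ord_E(a_i)\le\ord_E(s)$. Twisting by $cA$ and using global generation, we get a global section of $O_X(mH+cA)$ that vanishes along $E$ to order at most $mt\,d_E-P_{qm}(E)/q$. As a section of $O_X((m+c)A)$ over $U$, it has pole order at least $P_{qm}(E)/q$ along $E$. Now let $q\to\infty$.
\end{proof}

The second assertion is an orthogonality estimate in the style of \cite{BDPP}. It uses Siu's inequality
\begin{equation}\label{eq:siu}
\vol(B_1-B_2)\ge B_1^n-nB_1^{n-1}\cdot B_2
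\end{equation}
for nef $\Q$-divisors $B_1$ and $B_2$ on a projective variety of dimension $n$. The proof in \cite[Theorem~2.2.15 and Example~2.2.33]{Lazarsfeld} is valid in all characteristics.

\begin{proof}[Proof of Proposition~\ref{prop:moving}]
(1) By Lemma~\ref{lem:uniform}, the coefficients of $E$ in $G_m$ and in $G_{m'}$ both lie between $(1-c/m)\gamma(E)$ and $\gamma(E)$. Now use $\gamma(E)\le t\,d_E$.

(2) The class $(1+tc)A-L_m=t(cA-D)+(tD-G_m)$ is effective. Replacing the factors by multiples of $A$ one at a time, we see that any product of $n$ classes taken from $A$, $cA+D$ and the various $L_m$ lies between $0$ and $C$.

We first show that $D\cdot L_m^{n-1}\to0$. Set $\theta=(1-c/m)^{-1}$, and let $x\in(0,1]$ be rational. For sufficiently divisible $\ell$, a global section of $\ell(L_m+xD)$ is a section of $O_X(\ell A)$ over $U$. Its pole order along any $E$ is at most $\ell\gamma(E)\le\ell\theta P_m(E)/m$. So it is a global section of $\ell(A+\theta G_m)$, and
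\[
\vol(L_m+xD)\le\vol(A+\theta G_m)\le\theta^nL_m^n\le L_m^n+C/m.
\]
On the other hand, \eqref{eq:siu} with $B_1=L_m+x(cA+D)$ and $B_2=xcA$ gives
\[
\vol(L_m+xD)\ge L_m^n+nx\,D\cdot L_m^{n-1}-Cx^2.
\]
Hence $0\le D\cdot L_m^{n-1}\le C(x+1/(mx))$. Taking $x$ close to $m^{-1/2}$ proves the claim.

To improve the rate, write
\[
D\cdot L_m^{n-1}-D\cdot L_{m'}^{n-1}=\sum_{j=0}^{n-2}\bigl((cA+D)-cA\bigr)\cdot(G_m-G_{m'})\cdot L_m^jL_{m'}^{n-2-j}.
\]
Let $T$ be the product of $L_m^jL_{m'}^{n-2-j}$ with either $cA+D$ or $cA$. It is a product of nef classes, so (1) gives
\[
|(G_m-G_{m'})\cdot T|\le\frac{ct}m\,D\cdot T\le\frac{c^2t}m\,A\cdot T\le\frac Cm.
\]
Therefore $D\cdot L_m^{n-1}\le D\cdot L_{m'}^{n-1}+C/m$. Let $m'\to\infty$.
\end{proof}

\section{The concave hypersurface}\label{sec:hypersurface}

We keep the setting of Section~\ref{sec:moving}. In this section, we lower the dimension by one.

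\begin{theorem}\label{thm:hypersurface}
Let $S\subset U$ be a finite set. There exist a normal projective variety $Y$ of dimension $n-1$ and a morphism $\nu\colon Y\to X$, birational onto its image, such that $S\subset\nu(Y)$ and $(Y,\nu^{-1}(U))$ is concave.
\end{theorem}

The class of $Y$ will be close to a multiple of $L_m+A/n$, with $m$ large. If $Y$ is not concave, then the normalized pole orders of its sections converge to a function on the set of boundary divisors of a model. We show that this function has energy $O(1/m)$ on the dual graph of the boundary. It must rise from nearly $0$ to $1$, and we show that it has too little energy to do so.

\subsection{The energy of a boundary divisor}
Let $X'$ be a $\Q$-factorial model. In the sums below, $E$ runs over its boundary divisors and $\{E,E'\}$ over unordered pairs of distinct ones. Let $T$ be a product of $n-2$ nef classes, so that $E\cdot E'\cdot T\ge0$ for $E\ne E'$. For $B=\sum b_EE$ with all $b_E>0$, and real numbers $x_E$, we have
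\begin{equation}\label{eq:zariski}
\Bigl(\sum_Ex_Eb_EE\Bigr)^2\cdot T=\sum_Ex_E^2\,b_E\,(B\cdot E\cdot T)-\sum_{\{E,E'\}}b_Eb_{E'}(E\cdot E'\cdot T)(x_E-x_{E'})^2.
\end{equation}
This is the identity behind Zariski's lemma on the fibers of a surface, and it is checked by expanding both sides. The last sum is non-negative.

For a real function $f$ on the set of boundary divisors of $X'$, define the divisor $[f]$ and the \emph{energy} $\En_{X'}(f)$ by
\[
[f]=\sum_Ef_E\,d_E\,E,\qquad
\En_{X'}(f)=\sum_{\{E,E'\}}d_Ed_{E'}(E\cdot E'\cdot A^{n-2})(f_E-f_{E'})^2.
\]
Call a boundary divisor \emph{original} if its center on $X$ is a divisor, and \emph{shallow} if its center has codimension at most two. Call two distinct boundary divisors $E$, $E'$ \emph{adjacent} if $E\cdot E'\cdot A^{n-2}>0$. If $E$ is original, then $d_E=1$. Otherwise, the projection formula gives $D\cdot E\cdot A^{n-2}=E\cdot A^{n-1}=0$. So \eqref{eq:zariski} with $B=D$ and $T=A^{n-2}$ reads
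\begin{equation}\label{eq:energy}
[f]^2\cdot A^{n-2}=\sum_{E\text{ original}}f_E^2\,(D\cdot E\cdot A^{n-2})-\En_{X'}(f).
\end{equation}

\begin{lemma}\label{lem:graph}
Let $X'$ be a $\Q$-factorial model.
\begin{enumerate}
\item Every shallow boundary divisor of $X'$ is joined to an original one by a chain of boundary divisors in which consecutive members are adjacent.
\item Let $\rho\colon X'\to X_0$ be a morphism to another $\Q$-factorial model. Identify the boundary divisors of $X_0$ with their strict transforms. Then $\En_{X_0}(f)\le\En_{X'}(f)$ for every $f$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let the center of $E$ have codimension two, and let $z$ be its generic point. The fiber of $X'$ over $z$ has dimension one, and it is connected by Zariski's main theorem. Its components correspond to the boundary divisors with center $\overline{\{z\}}$. It meets the strict transform of any component of $D$ through $z$. Suppose that two of all these divisors meet at a point of the fiber. The closure of that point is a component of their intersection, and it is generically finite over $\overline{\{z\}}$. Hence $A^{n-2}$ is positive on it, and the two divisors are adjacent.

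(2) Write $[f]=\rho^*\rho_*[f]+J$, with $J$ exceptional for $\rho$. The projection formula gives
\[
[f]^2\cdot A^{n-2}=(\rho_*[f])^2\cdot A^{n-2}+J^2\cdot A^{n-2}.
\]
Since $A$ is nef and big on $X'$ and $J\cdot A^{n-1}=0$, the Hodge index inequality gives $J^2\cdot A^{n-2}\le0$. The sum over the original divisors in \eqref{eq:energy} is the same on $X'$ and on $X_0$, and the claim follows.
\end{proof}

\subsection{The main estimate}
\begin{proposition}\label{prop:estimate}
There exist an integer $m$ and a $\Q$-factorial model $X'$ resolving $m$ with the following property. Set $Q=L_m+A/n$. Then no function $f$ on the set of boundary divisors of $X'$ satisfies both of these conditions:
\begin{enumerate}
\item[(a)] $0\le f\le1$, and $f_E=1$ for some shallow $E$;
\item[(b)] $[f]\cdot E\cdot Q\cdot T\ge0$ for every boundary divisor $E$ and for $T\in\{A^{n-3},Q^{n-3}\}$.
\end{enumerate}
\end{proposition}
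\begin{proof}
Let $m\ge m_0\ge2c$. We will choose first $m_0$ and then $m$. By Lemma~\ref{lem:factorial}, there is a $\Q$-factorial model $X_0$ that resolves $m_0$, which we fix independently of $m$, and a $\Q$-factorial model $X'$ that resolves $m$ and dominates $X_0$. Suppose that $f$ satisfies (a) and (b) on $X'$. Write $L=L_m$ and $N=[f]$, so that $0\le N\le D$. Set
\[
\mu_E=d_E\,(E\cdot Q\cdot A^{n-2})\ge0.
\]
If $E$ is original, then $\mu_E\ge1/n$. Recall that $C_1$ and $C_2$ are not allowed to depend on $m_0$, $m$ or the models. We reach a contradiction in five steps.

\smallskip\noindent\textbf{That $f$ is small on average.}
The divisor $G_m=L-A$ is effective and supported on the boundary. Hence (b) gives $N\cdot(L-A)\cdot Q^{n-2}\ge0$. We have
\[
(L-A)(L+A/n)^{n-2}=L^{n-1}-\sum_{j=1}^{n-1}c_j\,L^{n-1-j}A^j,\qquad
c_j=n^{-j}\left(n\binom{n-2}{j-1}-\binom{n-2}{j}\right)>0.
\]
By Proposition~\ref{prop:moving}(2), it follows that
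\[
\sum_{j=1}^{n-1}c_j\,N\cdot L^{n-1-j}A^j\le N\cdot L^{n-1}\le D\cdot L^{n-1}\le C/m.
\]
Every term on the left is non-negative. The terms with $j=n-2$ and $j=n-1$ give
\begin{equation}\label{eq:average}
\sum_Ef_E\,\mu_E=N\cdot Q\cdot A^{n-2}\le C_1/m.
\end{equation}

\smallskip\noindent\textbf{That $f$ has small energy.}
Since $N$ is effective, (b) gives $N^2\cdot Q\cdot A^{n-3}\ge0$. Expand this by \eqref{eq:zariski}, with $B=D$ and $T=Q\cdot A^{n-3}$. Since $cA-D$ and $L$ are nef, we have
\begin{equation}\label{eq:compare}
d_E\,(D\cdot E\cdot T)\le c\,\mu_E,\qquad
E\cdot E'\cdot T\ge\frac1n\,E\cdot E'\cdot A^{n-2}\quad\text{for }E\ne E'.
\end{equation}
Therefore $0\le c\sum f_E^2\mu_E-\En_{X'}(f)/n$. Using $f_E^2\le f_E$ and \eqref{eq:average}, we get
\begin{equation}\label{eq:small}
\En_{X'}(f)\le C_2/m.
\end{equation}

We now fix $m_0$ so large that the number $\epsilon=ct/m_0$ satisfies
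\begin{equation}\label{eq:epsilon}
12\,\epsilon\,C_2<1.
\end{equation}

\smallskip\noindent\textbf{That $f$ is small on the fixed model.}
Let $\tau$ be the maximum of $f$ over the shallow boundary divisors of $X_0$. For original $E$, the bound \eqref{eq:average} gives $f_E\le nC_1/m$. By Lemma~\ref{lem:graph}(2) and \eqref{eq:small}, we have $\En_{X_0}(f)\le C_2/m$. Hence the values of $f$ at adjacent boundary divisors of $X_0$ differ by $O(m^{-1/2})$, with a constant that depends on $X_0$ but not on $m$, $X'$ or $f$. By Lemma~\ref{lem:graph}(1) applied to $X_0$, we get $\tau=O(m^{-1/2})$ in the same sense. We fix $m$ so large that this forces $\tau\le1/2$.

\smallskip\noindent\textbf{That $f$ equals $1$ at a divisor with $\mu_E>0$.}
Suppose that $f_E=1$ and $\mu_E=0$. With $T=Q\cdot A^{n-3}$, condition (b) and the first inequality in \eqref{eq:compare} give
\[
0\le(N-D)\cdot E\cdot T=\sum_{E'\ne E}(f_{E'}-1)\,d_{E'}\,(E\cdot E'\cdot T).
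\]
Every term on the right is non-positive, and hence zero. By the second inequality in \eqref{eq:compare}, we have $f_{E'}=1$ for every $E'$ adjacent to $E$.

Start from the shallow divisor given by (a), and follow a chain on $X'$ to an original divisor, as in Lemma~\ref{lem:graph}(1). Let $E_1$ be the first member of the chain with $\mu_{E_1}>0$. By what we have just seen, $f_{E_1}=1$. Since $\tau<1$, the divisor $E_1$ is not original. Thus $E_1\cdot A^{n-1}=0$, and so $E_1\cdot L\cdot A^{n-2}>0$. As $mL$ is Cartier, we conclude that
\begin{equation}\label{eq:integral}
E_1\cdot L\cdot A^{n-2}\ge1/m.
\end{equation}

\smallskip\noindent\textbf{That $f$ has large energy.}
Set $u=\max(f-\tau,0)$. Then $u$ vanishes at the original divisors, and $|u_E-u_{E'}|\le|f_E-f_{E'}|$. By \eqref{eq:energy},
\begin{equation}\label{eq:truncate}
\En_{X'}(f)\ge\En_{X'}(u)=-[u]^2\cdot A^{n-2}.
\end{equation}
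We estimate the right side using the divisor
\[
B=2\epsilon D+G_{m_0}-G_m=2\epsilon D+L_{m_0}-L.
\]
By Proposition~\ref{prop:moving}(1), its coefficients satisfy $\epsilon d_E\le b_E\le3\epsilon d_E$.

Suppose that $u_E>0$. By the definition of $\tau$, either $E$ is exceptional over $X_0$, or its center on $X$ has codimension at least three. The classes $D$, $L_{m_0}$ and $A$ come from $X_0$. So in both cases $D\cdot E\cdot A^{n-2}=L_{m_0}\cdot E\cdot A^{n-2}=0$, and hence
\[
B\cdot E\cdot A^{n-2}=-L\cdot E\cdot A^{n-2}.
\]
Apply \eqref{eq:zariski} with this $B$, with $T=A^{n-2}$, and with $x_E=u_Ed_E/b_E$. Discarding the sum over pairs, we get
\[
-[u]^2\cdot A^{n-2}\ge\sum_E\frac{u_E^2d_E^2}{b_E}\,(E\cdot L\cdot A^{n-2})\ge\frac{(1-\tau)^2d_{E_1}}{3\epsilon}\cdot\frac1m\ge\frac1{12\,\epsilon\,m}.
\]
In the second inequality, we have kept only the term of $E_1$ and used \eqref{eq:integral}. Together with \eqref{eq:small} and \eqref{eq:truncate}, this gives $12\,\epsilon\,C_2\ge1$, contrary to \eqref{eq:epsilon}.
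\end{proof}

\subsection{The choice of the hypersurface}
\begin{proof}[Proof of Theorem~\ref{thm:hypersurface}]
Take $X'$ and $Q$ as in Proposition~\ref{prop:estimate}. Let $H$ be an ample divisor on $X'$, and $S'\subset X'$ a finite set that maps onto $S$. For every $j\ge1$, the class $Q_j=Q+H/j$ is ample. For sufficiently large and divisible $\ell$, the divisors in $|\ell Q_j|$ through $S'$ define an immersion of $X'\setminus S'$. Let $Y'_j$ be a general one, and let $Y_j$ be its normalization.

The boundary of $X'$ is disjoint from $S'$, and its components have dimension at least two. By Bertini's theorem, $Y'_j$ is integral, and so is the scheme $Y'_j\cap E$ for every boundary divisor $E$. The generic point of $Y'_j\cap E$ is a smooth point of $X'$, and lies on no other boundary divisor. In particular, $Y'_j$ is regular there. Thus the boundary divisors of $Y_j$ are divisors $\Gamma_E$, one for each $E$, and the pullback of $E$ to $Y_j$ is exactly $\Gamma_E$. Moreover, $Y_j\to X$ is birational onto its image, and the image contains $S$. Let $V_j\subset Y_j$ be the preimage of $U$. We claim that $(Y_j,V_j)$ is concave for some $j$.

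Fix $j$, and let $s$ be a nonzero section of $O_{Y_j}(aA)$ over $V_j$, with $a\ge1$ and $r(s)>0$. Let $f^s$ be the function on the boundary divisors of $X'$ given by
\[
f^s_E=\frac{\max(0,-\ord_{\Gamma_E}s)}{r(s)\,d_E}.
\]
Clearly, $0\le f^s\le1$. By Lemma~\ref{lem:max}, we can compute $r(s)$ on the normalization of the image of $Y_j$ in $X$. It is therefore attained along some $\Gamma_E$ whose image in $X$ has dimension $n-2$. Such an $E$ is shallow. Hence $f^s$ satisfies condition (a) of Proposition~\ref{prop:estimate}.

Next, let $\sigma$ be either $s$ or the pullback of a general global section of $O_X(aA)$. In both cases, $\dv(\sigma)+r(s)[f^s]$ is an effective $\Q$-Cartier divisor on $Y_j$. Given $E$, the coefficient of $\Gamma_E$ in this divisor is zero for one of the two choices: the first if $s$ has a pole along $\Gamma_E$, and the second if not. Intersecting with $\Gamma_E$ and using the projection formula, we get
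\begin{equation}\label{eq:approx}
\Bigl(\frac{a}{r(s)}A+[f^s]\Bigr)\cdot E\cdot Q_j\cdot T\ge0\quad\text{for }T\in\{A^{n-3},Q^{n-3}\}.
\end{equation}

Suppose now that no $(Y_j,V_j)$ is concave. The class $A$ is big on $Y_j$. By Lemma~\ref{lem:formal}(1), for every $j$ we can choose $a_j\ge1$ and a section $s_j$ of $O_{Y_j}(a_jA)$ over $V_j$ with $r(s_j)\ge ja_j$. The functions $f^{s_j}$ are defined on a fixed finite set and take values in $[0,1]$, so a subsequence converges to a function $f$. This function satisfies (a). Passing to the limit in \eqref{eq:approx}, we see that it also satisfies (b). This contradicts Proposition~\ref{prop:estimate}.
\end{proof}

\section{The complete curves}\label{sec:curves}

From now on, $k=\Fbar$. In this section, we combine the preceding results.

\begin{theorem}\label{thm:criterion}
Let $(X,U)$ be a concave pair. Then every finite set $S\subset U$ lies on an irreducible complete curve contained in $U$.
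\end{theorem}
\begin{proof}
We use induction on $n=\dim X$. If $n=1$, then $U=X$, since an affine curve has regular functions with poles of arbitrarily large order.

Let $n\ge2$. Enlarge $S$ so that it has at least two points. It then suffices to find a morphism from an irreducible complete curve to $U$ whose image contains $S$. By \cite[Theorem~4.1]{deJong}, there is an alteration of $X$ by a smooth projective variety on which the preimage of $X\setminus U$ is a divisor. By Lemma~\ref{lem:formal}(2), we may pass to this alteration and lift $S$. So we assume that $X$ is smooth and that $D=X\setminus U$ is a reduced divisor.

If $D=0$, take a general complete intersection curve through $S$. Otherwise, apply Proposition~\ref{prop:surface} if $n=2$. If $n\ge3$, take $\nu\colon Y\to X$ as in Theorem~\ref{thm:hypersurface}, lift $S$ to $Y$, and apply the induction hypothesis to $(Y,\nu^{-1}(U))$.
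\end{proof}

\begin{theorem}\label{thm:main}
Let $g\ge2$, let $Z\subset M_g$ be a closed subvariety of dimension at least $2g$, and let $W\subset Z$ be a closed subset of codimension at least two. Then every finite subset of $Z\setminus W$ lies on an irreducible complete curve contained in $Z\setminus W$.
\end{theorem}
\begin{proof}
Let $X$ be the normalization of the closure of $Z$ in $\Mbar_g$, and let $U\subset X$ be the preimage of $Z\setminus W$. By Theorem~\ref{thm:concave} and Lemma~\ref{lem:formal}(2), the pair $(X,U)$ is concave. Lift the given points to $U$, join them by Theorem~\ref{thm:criterion}, and take the image of the resulting curve under the finite map $U\to Z\setminus W$.
\end{proof}

\begin{remark}\label{rem:sharp}
The bound $2g$ is sharp for every $p$, because the hyperelliptic locus is closed of dimension $2g-1$ and contains no complete curve. For odd $p$, this locus is affine. For any $p$, the Cornalba--Harris equality, proved in all characteristics by Yamaki \cite{Yamaki}, shows that $\lambda$ has degree zero on every complete family of smooth hyperelliptic curves. But $\lambda$ has positive degree on every complete curve in $M_g$, since it is ample on $A_g$ \cite[Chapter~V]{FC} and the Torelli map is injective on points.
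\end{remark}

\section{The gonality strata}\label{sec:gonality}

Let $g\ge2$. Denote by $M^1_{g,d}\subset M_g$ the closed subset of curves of gonality at most $d$, and set $M_g(d)=M^1_{g,d}\setminus M^1_{g,d-1}$. Every curve has gonality at most $(g+3)/2$ \cite{KL}. In this section, we decide which of the strata $M_g(d)$ contain complete curves.

\begin{theorem}\label{thm:gonality}
The stratum $M_g(d)$ contains a complete curve if and only if $3\le d\le g/2+1$. In this range, it has dimension $2g+2d-5$, and every finite subset of a component of this dimension lies on an irreducible complete curve in that component.
\end{theorem}

We first check that the classical dimension count is valid for all $p$.

\begin{lemma}\label{lem:dimension}
For $2\le d\le g/2+1$, we have $\dim M^1_{g,d}=2g+2d-5$.
\end{lemma}
\begin{proof}
Let $\phi\colon C\to\PP^1$ be a non-constant map of minimal degree $e\le d$. It is separable, since otherwise it would factor through the Frobenius twist of $C$, which has the same gonality as $C$. The first order deformations of $(C,\phi)$ are the sections of the cokernel of $T_C\to\phi^*T_{\PP^1}$, a torsion sheaf of length $2g+2e-2$. The automorphisms of $\PP^1$ act on such pairs with finite stabilizers, without changing $C$. Hence $\dim M_g(e)\le2g+2e-5$, which gives the upper bound.

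For the lower bound, consider the moduli stack of smooth curves over $\Z_{(p)}$. The locus of curves of gonality at most $d$ is closed in it. Its generic fiber is irreducible of dimension $2g+2d-5$ \cite{AC}. The closure of this generic fiber meets the special fiber, because some hyperelliptic curve of genus $g$ has good reduction at $p$; for $p=2$, take $y^2+y=x^{2g+1}$. The closure is flat over $\Z_{(p)}$, so its special fiber also has dimension $2g+2d-5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gonality}]
Let $3\le d\le g/2+1$. By Lemma~\ref{lem:dimension}, the stratum $M_g(d)$ has dimension $2g+2d-5$. Let $Z\subset M_g$ be the closure of a component of this dimension, and set $W=Z\cap M^1_{g,d-1}$. Then $\dim Z\ge2g+1$, and $\dim W\le\dim Z-2$ by the same lemma. The component is $Z\setminus W$, and Theorem~\ref{thm:main} applies to it.

Two cases remain. The stratum $M_g(2)$ contains no complete curve, by Remark~\ref{rem:sharp}. Finally, let $g\ge3$ be odd and $d=(g+3)/2$. By Lemma~\ref{lem:dimension}, the locus $M^1_{g,d-1}$ contains a prime divisor $B$ of $M_g$. By Moriwaki \cite{Moriwaki}, the group $\Pic(M_g)\otimes\Q$ is generated by $\lambda$, so $B$ has class $a\lambda$ for some $a\in\Q$. By Theorem~\ref{thm:main} with $Z=M_g$, some complete curve passes through a point of $B$ and a point outside $B$. Since $\lambda$ is positive on complete curves, we get $a>0$. Then $B$ meets every complete curve in $M_g$, and so $M_g(d)$ contains none.
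\end{proof}

\begin{remark}
A complete curve in $M_g(d)$ has a finite cover that carries a family of smooth curves. The scheme of pencils of degree $d$ on the fibers is proper and surjective over the base, so after a further finite cover the family carries a relative pencil. This pencil has no base points, since every fiber has gonality exactly $d$. Thus, for $3\le d\le g/2+1$, we obtain a non-isotrivial smooth fibration of genus $g$ over a smooth projective curve whose total space is a finite cover of degree $d$ of a ruled surface over the same curve.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AC}
E.~Arbarello and M.~Cornalba.
Footnotes to a paper of Beniamino Segre.
\emph{Math. Ann.}, 256:341--362, 1981.

\bibitem{ACG}
E.~Arbarello, M.~Cornalba, and P.~Griffiths.
\emph{Geometry of algebraic curves, Volume II}.
Springer, 2011.

\bibitem{AM}
E.~Arbarello and G.~Mondello.
Two remarks on the Weierstrass flag.
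In \emph{Compact moduli spaces and vector bundles}, Contemp. Math. 564. Amer. Math. Soc., 2012.

\bibitem{Artin}
M.~Artin.
Some numerical criteria for contractability of curves on algebraic surfaces.
\emph{Amer. J. Math.}, 84:485--496, 1962.

\bibitem{BYH}
I.~Ben Yaacov and E.~Hrushovski.
Globally valued function fields: existential closure.
arXiv:2212.07269.

\bibitem{BMS}
M.~Blickle, M.~Musta\c t\u a, and K.~Smith.
Discreteness and rationality of $F$-thresholds.
\emph{Michigan Math. J.}, 57:43--61, 2008.

\bibitem{BDPP}
S.~Boucksom, J.-P. Demailly, M.~P\u aun, and T.~Peternell.
The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension.
\emph{J. Algebraic Geom.}, 22:201--248, 2013.

\bibitem{CMPT}
T.~Chinburg, L.~Moret-Bailly, G.~Pappas, and M.~Taylor.
Finite morphisms to projective space and capacity theory.
arXiv:1201.0678.

\bibitem{Choi}
D.~Choi.
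Complete subvarieties of $M_{g,n}$ and a lifting problem.
arXiv:2304.08568.

\bibitem{deJong}
A.~J. de Jong.
Smoothness, semi-stability and alterations.
\emph{Publ. Math. IH\'ES}, 83:51--93, 1996.

\bibitem{Diaz}
S.~Diaz.
A bound on the dimensions of complete subvarieties of $\mathcal M_g$.
\emph{Duke Math. J.}, 51:405--408, 1984.

\bibitem{FC}
G.~Faltings and C.-L. Chai.
\emph{Degeneration of abelian varieties}.
Springer, 1990.

\bibitem{FL}
C.~Fontanari and E.~Looijenga.
A perfect stratification of $\mathcal M_g$ for $g\le5$.
\emph{Geom. Dedicata}, 136:133--143, 2008.

\bibitem{HM}
J.~Harris and I.~Morrison.
\emph{Moduli of curves}.
Springer, 1998.

\bibitem{Keel}
S.~Keel.
Basepoint freeness for nef and big line bundles in positive characteristic.
\emph{Ann. of Math. (2)}, 149:253--286, 1999.

\bibitem{KL}
S.~Kleiman and D.~Laksov.
On the existence of special divisors.
\emph{Amer. J. Math.}, 94:431--436, 1972.

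\bibitem{Lazarsfeld}
R.~Lazarsfeld.
\emph{Positivity in algebraic geometry I}.
Springer, 2004.

\bibitem{Looijenga}
E.~Looijenga.
On the tautological ring of $\mathcal M_g$.
\emph{Invent. Math.}, 121:411--419, 1995.

\bibitem{Moriwaki}
A.~Moriwaki.
The $\mathbb Q$-Picard group of the moduli space of curves in positive characteristic.
\emph{Internat. J. Math.}, 12:519--534, 2001.

\bibitem{Mustata}
M.~Musta\c t\u a.
The non-nef locus in positive characteristic.
In \emph{A celebration of algebraic geometry}, Clay Math. Proc. 18. Amer. Math. Soc., 2013.

\bibitem{Oort}
F.~Oort.
Subvarieties of moduli spaces.
\emph{Invent. Math.}, 24:95--119, 1974.

\bibitem{Rumely}
R.~Rumely.
The Fekete--Szeg\H o theorem with local rationality conditions on curves.
arXiv:1203.1213.

\bibitem{Yamaki}
K.~Yamaki.
Cornalba--Harris equality for semistable hyperelliptic curves in positive characteristic.
\emph{Asian J. Math.}, 8:409--426, 2004.

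\bibitem{Zaal}
C.~Zaal.
A complete surface in $M_6$ in characteristic $>2$.
\emph{Compositio Math.}, 119:209--212, 1999.

\end{thebibliography}

\end{document}
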